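\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\re}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}

\title{Homoclinic classes for generic $C^r$ H\'enon-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a connecting lemma for pseudo-orbits in the $C^r$ topology, $2\le r\le\infty$, for surface maps close to one-dimensional ones. These maps form an open set that contains H\'enon maps with small Jacobian and Newhouse domains. For a generic map in this set, the closure of every unstable manifold is an attracting set, and pseudo-orbits starting at nonwandering points can be replaced by true orbits. Distinct homoclinic classes are disjoint and form no cycles. For finite $r$ we also show that a homoclinic class is the intersection of the closures of its stable and unstable manifolds, is the nonwandering part of its chain recurrence class, and is maximal transitive.
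\end{abstract}

\section{Introduction}

We study homoclinic classes of generic smooth dissipative surface maps. The homoclinic class $H(p)$ of a saddle $p$ is the closure of the transverse intersections between the stable and unstable manifolds of its orbit.

Carballo, Morales and Pacifico \cite{CMP} showed that homoclinic classes of $C^1$ generic systems are maximal transitive, are pairwise disjoint or equal, and form no cycles. Their proof rests on two generic facts: $\cl(W^u(p))$ is Lyapunov stable, and $H(p)=\cl(W^u(p))\cap\cl(W^s(p))$. Bonatti and Crovisier \cite{BC} then proved that pseudo-orbits of a $C^1$ generic diffeomorphism can be replaced by true orbits. All of this comes from Hayashi's connecting lemma \cite{Ha,WX}, whose proof is specific to the $C^1$ topology.

Much less is known for $r\ge2$ (see \cite{Cr}). Robinson \cite{Ro} and Pixton \cite{Pi} created homoclinic points on the sphere when the unstable manifold of a saddle accumulates on its own stable manifold. Asaoka and Irie \cite{AI} proved a $C^\infty$ closing lemma for Hamiltonian surface maps. Buzzi, Crovisier and Sarig \cite{BCS} showed that distinct homoclinic classes of a smooth surface diffeomorphism meet in a set of zero entropy. For strongly dissipative maps of the disc, Crovisier and Pujals \cite{CP} proved that periodic points accumulate on the support of every invariant measure. There are finer results under zero entropy \cite{CPT} and under non-recurrence of the critical set \cite{CP2}.

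In this paper we obtain the two facts above, and their main consequences, in the $C^r$ topology for all maps sufficiently close to one-dimensional ones. We assume nothing about entropy, critical points or domination. To our knowledge these are the first such results on an open set of dissipative maps with persistent homoclinic tangencies.

We use the following notation. Let $R=[-1,1]^2$, $2\le r\le\infty$, $A\ge10$ and $b>0$. We write $\cH^r(A,b)$ for the space of $C^r$ embeddings $f:R\to(-1+1/A,\,1-1/A)^2$ such that, everywhere on $R$,
\[
\|Df\|<A,\qquad \|D^2f\|<A,\qquad |\partial_yf|<b,\qquad \|D\partial_yf\|<b .
\]
It is open in the $C^r$ topology, hence a Baire space. After an affine rescaling, the H\'enon map $(x,y)\mapsto(1-ax^2+\beta y,\,x)$ with $0<a<2$ belongs to it, for some $A=A(a)$ and all small $\beta\ne0$. Thus, for suitable $A$ and every $b$, this space contains Newhouse domains \cite{Ne} and the strange attractors of \cite{BeC,MV}. We always assume $Ab<1$. Then $|\det Df|<1$, and hyperbolic periodic points are saddles or sinks.

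We denote by $W^s(p)$ and $W^u(p)$ the invariant manifolds of the orbit of $p$, and by $\Omega(f)$ the nonwandering set. For a sink, $H(p)$ is its orbit. We write $x\dashv y$ if for every $\epsilon>0$ there is an $\epsilon$-pseudo-orbit from $x$ to $y$. The chain recurrence class of $p$ is $C(p)=\{x:\ p\dashv x\dashv p\}$. A compact set $Z=f(Z)$ is \emph{attracting} if $Z=\bigcap_{n\ge0}f^n(U)$ for an open set $U$ with $f(\cl U)\subset U$. In that case $x\in Z$ and $x\dashv y$ imply $y\in Z$. Finally, compact invariant sets $\Lambda_1,\dots,\Lambda_n$ form a \emph{cycle} if for each $i$ (mod $n$) some orbit tends to $\Lambda_i$ in the past and to $\Lambda_{i+1}$ in the future.

\begin{maintheorem}\label{thA}
For every $A$ there is $b_0>0$ such that, if $b\le b_0$ and $2\le r\le\infty$, every $f$ in a residual subset of $\cH^r(A,b)$ has the following properties.
\begin{enumerate}
\item For every periodic point $p$, the set $\cl(W^u(p))$ is attracting.
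\item If $p,q$ are periodic and $p\dashv q$, then $W^u(p)$ meets $W^s(q)$ transversally.
\item If $x\in\Omega(f)$ and $x\dashv y$, then every neighborhood of $x$ has a forward iterate meeting any given neighborhood of $y$.
\item A chain recurrence class contains at most one homoclinic class. In particular, distinct homoclinic classes are disjoint, and no two or more of them form a cycle.
\end{enumerate}
\end{maintheorem}

Items (2) and (3) are the connecting lemma for pseudo-orbits in its generic form. Item (1) is stronger than Lyapunov stability, and in this form it fails for $C^1$ generic diffeomorphisms in dimension three \cite{BLY}. For finite $r$ we can also identify the homoclinic classes.

\begin{maintheorem}\label{thB}
For every $A$ and every finite $r\ge2$ there is $b_1>0$ such that, if $b\le b_1$, every $f$ in a residual subset of $\cH^r(A,b)$ satisfies
\[
H(p)=\cl(W^u(p))\cap\cl(W^s(p))=C(p)\cap\Omega(f)
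\]
for every periodic point $p$.
\end{maintheorem}

\begin{clly}\label{cor1}
For generic $f$ as in Theorem \ref{thA}, every Lyapunov stable homoclinic class is a transitive attracting set.
\end{clly}

\begin{clly}\label{cor2}
For generic $f$ as in Theorem \ref{thB}:
\begin{enumerate}
\item a homoclinic class contains every transitive set that meets it;
\item the map $p\mapsto H(p)$ is upper semicontinuous on the set of periodic points;
\item a nonwandering point is a limit of periodic points as soon as its chain recurrence class contains a periodic orbit.
\end{enumerate}
\end{clly}

Let us describe the proof. The usual obstacle to a smooth connecting lemma is that the orbit to be moved may cross the support of the perturbation many times. We avoid it by choosing a different orbit. Section \ref{s-leaf} provides long contracted curves at most times of any orbit segment whose derivative is not too small. These curves go back to Benedicks and Carleson \cite{BeC}; see also \cite{MV,WY}. As in \cite{CP}, we use that they separate the square. In Section \ref{s-att} we show that they cross unstable manifolds. It follows that an orbit near $\cl(W^u(p))$ is approximated, with exponentially small error, by an orbit that has only recently left a fixed local unstable manifold. In Section \ref{s-con} we move this second orbit by a smooth perturbation. The theorems are deduced in Section \ref{s-pr}, using semicontinuity as in \cite{CMP}.

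\begin{rk}
We do not obtain all the conclusions of \cite{CMP,BC}. The closing lemma for chain recurrence classes without periodic orbits remains open, and so does Theorem \ref{thB} for $r=\infty$. We also do not show that homoclinic classes are saturated, nor that $C(p)$ has no wandering points. For this one would have to exclude generically the wandering domains of Kiriki and Soma \cite{KS}.
\end{rk}

\section{Stable leaf lemmas}\label{s-leaf}

Fix $A$ and a number $L\ge20$, and set
\[
\lambda=A^{-L},\qquad \kappa=\lambda^{11},\qquad \sigma=\lambda^{30}.
\]
We will take $L=20$ for Theorem \ref{thA} and $L=\max(20,5r)$ for Theorem \ref{thB}. The only condition on $b$ is that it be small enough for Lemma \ref{l-leaf}. We use freely that $\|Df^n\|\le A^n$ and that $Df^n$ is $A^{2n}$-Lipschitz.

Let $1\le n\le\infty$. A point $z$ is \emph{$n$-regular} if some unit vector $v$ satisfies $|Df^k(z)v|\ge\kappa^k$ for all $k\le n$. A \emph{leaf of order $n$} is a graph $\ell=\{(\psi(y),y):|y|\le1\}$ that meets $f(R)$, where $\psi$ is $\frac1{4A}$-Lipschitz and
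\[
|f^k(w)-f^k(w')|\le\sigma^k|w-w'|\qquad\text{for all }w,w'\in\ell,\ 0\le k\le n .
\]
A leaf has diameter less than $3$, and it separates $R$ into a left and a right side. A sequence of leaves whose orders tend to infinity has a subsequence converging to a leaf of infinite order.

\begin{lemma}\label{l-leaf}
If $b$ is small enough in terms of $A$ and $L$, then every $n$-regular point of $f(R)$ lies on a leaf of order $n$.
\end{lemma}

This is a version of the classical construction mentioned above. The Appendix gives a proof under our hypotheses. The next lemma is of Pliss type \cite{Pl}.

\begin{lemma}\label{l-pliss}
Let $N\ge25$ and $\|Df^N(a)\|\ge\lambda^{2N}$. There is a set $I\subset[1,N/2]$ of at least $N/4$ integers such that $f^i(a')$ is $(N-i)$-regular whenever $i\in I$ and $|a'-a|\le\lambda^{12N}$.
\end{lemma}

\begin{proof}
Let the unit vector $v$ realize the norm, and put $v_j=Df^j(a)v$. Call $i\in[0,N)$ bad if $|v_{i+k}|<\lambda^{10k}|v_i|$ for some $k\le N-i$. Going from left to right, we cover the bad times by disjoint intervals $[i,i+k)$ of this kind. If their total length is $m$, then $\lambda^{2N}\le\lambda^{10m}A^N$, so $m\le0.205N$. Let $I$ be the set of remaining times in $[1,N/2]$.

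For $i\in I$ and $k\le N-i$, the matrices $Df^k(f^i(a))$ and $Df^k(f^i(a'))$ differ by at most $A^{2N}\lambda^{12N}\le\lambda^{10k}/2$. Since $\lambda^{10k}/2\ge\kappa^k$, the lemma follows.
\end{proof}

We also need two remarks about saddles. First, every saddle orbit contains an $\infty$-regular point: take a point where the iterates of an unstable vector have minimal length.

Second, let $z$ be a saddle. A leaf of infinite order through $z$ is an arc of $W^s(z)$, and its points within distance $\epsilon$ of $z$ stay within $\epsilon$ of the orbit of $z$. Hence all these leaves coincide with the local stable manifold in a fixed neighborhood of $z$. A sufficiently short local unstable arc meets each of them only at $z$, and its two halves lie on opposite sides.

\section{Attracting sets}\label{s-att}

In this section all periodic points of $f$ are hyperbolic. We consider two kinds of sets $\Sigma$:
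\begin{itemize}
\item $\Sigma=W^u(p)$, where $p$ is a saddle of period $\pi$;
\item $\Sigma=\bigcup_{n\ge0}f^n(U)$, where $U$ is an open disc with closure in the interior of $R$ and $f^\pi(U)\cap U\neq\emptyset$ for some $\pi\ge1$.
\end{itemize}
In both cases $\Sigma$ is a union of path-connected sets $\Sigma_j$, $j\in\mathbb Z/\pi\mathbb Z$, with $f(\Sigma_j)\subset\Sigma_{j+1}$. Put
\[
Y_j=\bigcap_{n\ge0}f^{n\pi}(\cl\Sigma_j),\qquad Z=\bigcup_jY_j .
\]
Each $Y_j$ is a continuum contained in $\cl\Sigma_j$, and $f(Y_j)=Y_{j+1}$. In the first case $Z=\cl(W^u(p))$. In the second, $Z$ is the set of limits of sequences $f^{n_m}(u_m)$ with $u_m\in U$ and $n_m\to\infty$.

A \emph{branch} of a saddle point $z$ is one of the two halves of the unstable curve through $z$. We call it \emph{admissible} if it is contained in some $Y_j$. Iterates of admissible branches are admissible.

\begin{lemma}\label{l-side}
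Let $z\in Y_j$ be a saddle and $\ell$ a leaf of infinite order through $z$. If $Y_j$ has a point on one side of $\ell$, then the branch of $z$ that starts on this side is admissible.
\end{lemma}

\begin{proof}
Let $m$ be a multiple of $\pi$ such that $f^m$ fixes $z$ and both of its branches. Choose $n$ so that $f^{nm}(\ell)$ lies in a Hartman--Grobman neighborhood of $z$. Since $Y_j$ is a continuum, an arbitrarily thin strip along $\ell$, on the given side, contains a subcontinuum $K\subset Y_j$ joining $\ell$ to the other edge of the strip.

If the strip is thin enough, $f^{nm}(K)$ lies in the Hartman--Grobman neighborhood and joins the local stable manifold to a point on the side of the given branch. In linearizing coordinates one sees that its $f^m$-iterates accumulate on the whole branch. These iterates are contained in $Y_j$.
\end{proof}

The main lemma of this section says that the leaves given by Lemma \ref{l-pliss} cross one of finitely many fixed arcs.

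\begin{lemma}\label{l-cross}
There are $\delta_0>0$, $N_0\ge25$, a compact set $V$ contained in the basins of finitely many sinks, and a finite family $\cJ$ of compact arcs, with the following properties. Each $J\in\cJ$ is of one of two types:
\begin{enumerate}
\item[(I)] $J$ is contained in some $\Sigma_j$;
\item[(II)] $J$ is a local unstable arc of a saddle $z_J\in Z$, and its halves lie on opposite sides of a leaf $\ell_J\ni z_J$ of infinite order.
\end{enumerate}
Suppose that $N\ge N_0$, that $a,f(a),\dots,f^N(a)$ are within $\delta_0$ of $Z$, and that $\|Df^N(a)\|\ge\lambda^{2N}$. Then there is $i\in[1,N/2]$ such that either $f^i(a)\in V$, or some $J\in\cJ$ satisfies:
\begin{enumerate}
\item[(a)] if $|a'-a|\le\lambda^{12N}$, a leaf of order $N-i$ through $f^i(a')$ meets $J$;
\item[(b)] if $J$ has type (I), these leaves also meet $Z$;
\item[(c)] if $J$ has type (II), every $Y_j$ that contains $f^i(a)$ contains $z_J$.
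\end{enumerate}
\end{lemma}

\begin{proof}
List countably many arcs of type (I), so that any two open sets meeting the same $\Sigma_j$ are joined by one of them. List also one short arc of type (II) for each $\infty$-regular saddle of $Z$, and a compact neighborhood inside the basin of each sink of $Z$.

If the lemma is false, then for every $m\ge25$ it fails with $\delta_0=1/m$, $N_0=m$ and the first $m$ items of each list. Let $(a_m,N_m)$ be a counterexample, and let $I_m$ be given by Lemma \ref{l-pliss}. Along a subsequence,
\[
\frac1{N_m}\sum_{i\in I_m}\delta_{f^i(a_m)}\to\eta,\qquad
\frac1{N_m}\sum_{0\le i<N_m}\delta_{f^i(a_m)}\to\nu .
\]
Here $\nu$ is an invariant probability on $Z$, and $0\ne\eta\le\nu$. Every $z\in\supp\eta$ is a limit of points $f^{i_m}(a_m)$ with $i_m\in I_m$, so it is $\infty$-regular. If $z$ is a sink, these points eventually lie in $V$, a contradiction.

Otherwise it suffices to find $z\in\supp\eta$ and a listed arc $J$ whose endpoints are separated by every leaf of infinite order through $z$. Indeed, the points $f^{i_m}(a')$ with $|a'-a_m|\le\lambda^{12N_m}$ converge uniformly to $z$. By Lemmas \ref{l-leaf} and \ref{l-pliss} they lie on leaves of order $N_m-i_m\to\infty$. By compactness these leaves separate the endpoints of $J$ for large $m$. This gives (a), and we will check (b) and (c) along the way.

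If $\eta$ has an atom $z$, then $z$ is periodic, so it is a saddle. We take its local unstable arc. Property (c) holds for large $m$ because the $Y_j$ are finitely many closed sets.

Suppose that $\eta$ has no atom. Let $W\subset Z$ be an equivalence class for the relation of being forward asymptotic. If $\nu(W)>0$, then $f^k(W)=W$ for some $k\ge1$. So $\dist(f^{n+k}(w),f^n(w))\to0$ for $w\in W$, and every recurrent point of $W$ is periodic. Since there are only countably many periodic points, $\eta(W)=0$ in all cases.

Therefore some $Y_j$ contains three pairwise non-asymptotic points $z',z,z''$ of $\supp\eta$. Choose leaves $\ell',\ell,\ell''$ of infinite order through them. These leaves are disjoint, and we label them from left to right. Any other leaf of infinite order through $z$ also misses $\ell'$ and $\ell''$, so it lies between them. The leaves through $z$ form a compact family, so they all separate a neighborhood of $z'$ from a neighborhood of $z''$. We take a listed arc $J\subset\Sigma_j$ joining these neighborhoods. For large $m$ the approximating leaves also separate $z'$ from $z''$. Hence they meet the continuum $Y_j$, which is (b).
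\end{proof}

\begin{prop}\label{p-att}
If $W^u(z)\subset Z$ for every saddle $z\in Z$, then $Z$ is attracting.
\end{prop}

\begin{proof}
By a standard criterion \cite[Chapter II]{Co}, it is enough to show that every backward orbit contained in a small neighborhood of $Z$ lies in $Z$. Suppose not. After shifting the index, we get backward orbits $(a_{-n})_{n\ge0}$ such that $d=\dist(a_0,Z)>0$ is arbitrarily small and $\dist(a_{-n},Z)\le2d$ for all $n$.

Let $N=\lfloor\log(1/d)/(4\log A)\rfloor$, and let $z\in Z$ be within $2d$ of $a_{-N}$. Then
\[
d\le|f^N(z)-a_0|\le2d\,\|Df^N(a_{-N})\|+4d^2A^{2N},
\]
so $\|Df^N(a_{-N})\|\ge1/4\ge\lambda^{2N}$. Apply Lemma \ref{l-cross} to $a_{-N}$, and let $i$ be the resulting time.

Near $V$ the derivatives of $f^n$ tend to zero uniformly. So if $a_{i-N}\in V$, then $d\le o(1)\cdot2d$, which is absurd. Otherwise a leaf of order $N-i$ through $a_{i-N}$ meets $Z$, because arcs of type (II) are now contained in $Z$. This gives $d\le3\sigma^{N/2}\le3A^{-300N}$, whereas $d>A^{-4(N+1)}$.
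\end{proof}

We now construct the approximating orbits. Say that a point $w$ is \emph{available} if it belongs to an arc of type (I), or is one of the saddles $z_J$, or belongs to an admissible half of an arc of type (II). The available points form a compact set.

\begin{lemma}\label{l-track}
Let $n$ be large, and let $a_{-n},\dots,a_0$ be an orbit segment within $\delta_0$ of $Z$ that is not in the basin of a sink. Assume either that the segment lies in $Z$, or that all branches of saddles of $Z$ are admissible. Then there are $i\le n$ and an available point $w$ such that
\[
|f^k(w)-a_{k-i}|\le6\lambda^{k/2}\quad(0\le k\le i),\qquad |f^i(w)-a_0|\le\lambda^{n/2}.
\]
How large $n$ must be does not depend on the segment.
\end{lemma}

\begin{proof}
Call a time interval $[-m,N-m]$, with $N\ge N_0$, \emph{expanding} if $\|Df^N(a_{-m})\|\ge\lambda^{2N}$. In the first half of such an interval, Lemma \ref{l-cross} gives a time $-i$ and a leaf through $a_{-i}$ that meets some $J\in\cJ$. We claim that there is an available $w$ with
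\begin{equation}\label{e-restart}
|f^k(w)-a_{k-i}|\le6\sigma^k\quad\text{until the end of the interval.}
\end{equation}
If $J$ has type (II) and the leaf meets $\ell_J$, take $w=z_J$. In all other cases let $w$ be a point where the leaf meets $J$. For type (II), $w$ is then on the same side of $\ell_J$ as $a_{-i}$. So $w$ is available, either by hypothesis or by (c) and Lemma \ref{l-side}. This proves the claim.

Next, there is $n_1$, independent of the segment, such that the first $n_1$ steps contain an expanding interval of length $N_0$. Otherwise, since the complement of the basins of sinks is compact, it would contain a point $a$ with $\|Df^{N_0}(f^j(a))\|\le\lambda^{2N_0}$ for all $j\ge0$. A ball of fixed radius about each $f^j(a)$ would then be contracted by $f^{N_0}$. One of these balls would be mapped into itself by an iterate, and $a$ would be attracted to a sink.

We proceed by induction on time. At a time $-m$ we keep an available $w$, an integer $i\ge m$ and an integer $D\ge\max(2N_0,i-m)$ such that
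\[
|f^{i-m}(w)-a_{-m}|\le\lambda^D,\qquad |f^k(w)-a_{k-i}|\le6\lambda^{k/2}\quad(0\le k\le i-m).
\]
By (\ref{e-restart}), this holds with $D=2N_0$ at the end of the expanding interval just found.

Put $N=\lfloor D/2\rfloor$. During the next $N$ steps the distance between the two orbits is at most $A^N\lambda^D\le\lambda^{0.9D}$. The corresponding values of $k$ are at most $3D/2$, so the bound $6\lambda^{k/2}$ persists. If $N\le m$, we replace $(m,D)$ by $(m-N,D+N)$, as follows.
\begin{itemize}
\item If $[-m,N-m]$ is not expanding, we keep $w$. The new distance is at most $\lambda^{2N}\lambda^D+A^{2N}\lambda^{2D}\le\lambda^{D+N}$.
\item If it is expanding, we take the new pair $(w,i)$ given by (\ref{e-restart}). The new distance is at most $6\sigma^{N/2}=6\lambda^{15N}\le\lambda^{D+N}$.
\end{itemize}
The sum $m+D$ stays constant, and it is at least $n-n_1$. We stop when $m<N$. At that point $3D/2\ge n-n_1$, so the distance at time $0$ is at most $\lambda^{0.9D}\le\lambda^{0.6(n-n_1)}\le\lambda^{n/2}$.
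\end{proof}

\section{Homoclinic classes}\label{s-con}

Fix a countable basis of the interior of $R$ made of open discs whose closures lie in the interior. From now on the discs $U$ of Section \ref{s-att} belong to this basis.

Let $q$ be a saddle, and let $E$ be either such a disc or a branch of a saddle. The maps $g$ for which the continuation $E_g$ meets $W^s(q_g)$ transversally form an open set. (For a disc, $E_g=E$ and every intersection is transverse.) Also, $g\mapsto H(p_g)$ is lower semicontinuous. Locally there are only countably many choices of $E$, $q$ and $p$, and the space of maps is separable. So the localization argument of \cite[Section 3]{CMP} gives a residual set $\cR\subset\cH^r(A,b)$ of Kupka--Smale maps $f$ with two properties.
\begin{enumerate}
\item[(G1)] If $E_g$ meets $W^s(q_g)$ for maps $g$ arbitrarily $C^r$ close to $f$, then $E$ meets $W^s(q)$.
\item[(G2)] Each map $g\mapsto H(p_g)$ is continuous at $f$.
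\end{enumerate}
For (G1) we have used that an intersection can be made transverse by a small local perturbation. Note one consequence of (G1). If the closure of a disc $U$ of the basis meets $W^s(q)$, then $U$ itself does: it suffices to conjugate $f$ by a diffeomorphism close to the identity.

The main result of this section is the following.

\begin{thm}\label{t-con}
Let $f\in\cR$, $2\le r\le\infty$, and let $\Sigma$ and $Z$ be as in Section \ref{s-att}. Then $\Sigma$ meets $W^s(q)$ for every saddle $q\in Z$.
\end{thm}

\begin{proof}
Suppose that $\Sigma\cap W^s(q)=\emptyset$. After replacing $q$ by an iterate, there is a leaf $\ell$ of infinite order through $q$.

First, \emph{no admissible branch meets $W^s(q)$}. Indeed, such an intersection would be transverse, so an iterate of the branch would cross $\ell$. Then some $Y_j$ would have points on both sides of $\ell$. The same would hold for the connected set $\Sigma_j$, which would therefore meet $\ell$.

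Second, \emph{$Z$ contains a point $y\in\ell$ close to $q$ and different from $q$}. Let $K$ be $\cl U$, or a compact fundamental domain of $W^u(p)$, according to the kind of $\Sigma$. It is disjoint from $W^s(q)$, and $f^{n_m}(u_m)\to q$ for some $u_m\in K$ and $n_m\to\infty$. Take a Hartman--Grobman neighborhood of the orbit of $q$ disjoint from $K$. Consider the last point of each of these orbit segments outside that neighborhood. These points accumulate on a point of $W^s(q)$ that is not on the orbit of $q$. The corresponding times tend to infinity, since $K\cap W^s(q)=\emptyset$, so the limit point is in $Z$. A suitable iterate of it is the required $y$.

Put $y_{-k}=f^{-k}(y)\in Z$. The point $y$ is not periodic and is not in the basin of a sink. Near $y$, choose a $C^2$ function $h$ with zero set $\ell$ and $\|Dh(y)\|=1$. Define the covectors
\[
\xi_k=Dh(y)\circ Df^k(y_{-k}).
\]

\medskip\noindent\emph{Step 1: $\|\xi_N\|\le\lambda^{2N}$ for all large $N$.}
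Suppose that $\xi_N(v)>\lambda^{2N}$ for a unit vector $v$ and a large $N$. Then Lemma \ref{l-cross} applies to $y_{-N}$. It gives a time $i$ and an arc $J$, since the orbit of $y$ avoids $V$.

Let $a^\pm=y_{-N}\pm\lambda^{12N}v$. By Taylor's formula,
\[
\pm h(f^N(a^\pm))\ge\lambda^{14N}-O(A^{2N}\lambda^{24N}).
\]
There are leaves of order $N-i$ through $f^i(a^\pm)$ meeting $J$ at points $w^\pm$, and
\[
|f^{N-i}(w^\pm)-f^N(a^\pm)|\le3\sigma^{N/2}=3\lambda^{15N}.
\]
Hence the two points $f^{N-i}(w^\pm)$ lie on opposite sides of $\ell$. So the subarc of $J$ between $w^-$ and $w^+$ meets $W^s(q)$. This is impossible if $J$ has type (I).

Suppose that $J$ has type (II). The two leaves and the curve $f^i([a^-,a^+])$ form a connected set, and $f^{N-i}$ maps it very close to $y$. On the other hand, $f^{N-i}(\ell_J)$ is very close to the orbit of $z_J$, which does not contain $y$. Since $\cJ$ is finite, the connected set misses $\ell_J$ when $N$ is large. Thus $w^-$, $w^+$ and $y_{i-N}$ are on the same side of $\ell_J$. By (c) and Lemma \ref{l-side}, the subarc lies in an admissible branch. This is again impossible.

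\medskip\noindent\emph{Step 2: the orbit to be moved.}
Apply Lemma \ref{l-track} to $y_{-n},\dots,y_0$, and let $n\to\infty$. The resulting integers $i$ tend to infinity. Otherwise $y$ would be an iterate of an available point, so it would be periodic, or lie in $\Sigma$, or lie in an admissible branch. Also, since $y$ is not periodic, $w$ is not periodic for large $n$.

Now replace $w$ by a backward iterate of bounded order, and pass to a subsequence. We may then assume that all the points $w$ lie in one set $E$, and that one of the following holds:
\begin{itemize}
\item $E=U$;
\item $E$ is a branch, contained in $\Sigma$ or admissible, and the backward orbits of the points $w$ stay at a definite distance from $y$.
\end{itemize}
In both cases $E\cap W^s(q)=\emptyset$. Writing $w_{-k}=f^{i-k}(w)$, we have, with a constant $C$ independent of $i$,
\begin{equation}\label{e-near}
|w_{-k}-y_{-k}|\le C\lambda^{(i-k)/2}\qquad(0\le k\le i).
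\end{equation}

\medskip\noindent\emph{Step 3: the perturbation.}
By Step 1 there is $k_0$ with $\sum_{k>k_0}\|\xi_k\|<1/4$. Choose a small ball $O$ centered at $y$ whose closure misses $y_{-1},\dots,y_{-k_0}$ and all the sets $f^n(\ell\cap O)$, $n\ge1$. When $E$ is a branch, we also require it to miss the backward orbits of the points $w$.

Fix a $C^\infty$ vector field $X$ supported in $O$, with $|X|\le1$ and $\xi_0(X(y))=1$. For small $t$ put
\[
g_t=(\mathrm{id}+tX)\circ f,\qquad \varphi(t)=h(g_t^i(w)).
\]
Then $\ell\cap O\subset W^s(q_{g_t})$ and $w\in E_{g_t}$. The first and second $t$-derivatives of $g_t^i(w)$ are $O(A^i)$ and $O(A^{2i})$. Hence, for $|t|\le t_i=A^{-3i}$, the point $g_t^i(w)$ is close to $y$ and $\varphi''(t)=O(A^{2i})$. By (\ref{e-near}), $\varphi(0)=O(A^{-10i})$. Moreover,
\[
\varphi'(0)=\sum_{k=0}^{i-1}\xi'_k(X(w_{-k})),\qquad \xi'_k=Dh(w_0)\circ Df^k(w_{-k}).
\]
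Let $k'=\lfloor i/2\rfloor$. For $k\le k'$, (\ref{e-near}) gives $|w_{-k}-y_{-k}|=O(A^{-5i})$, so $\|\xi'_k-\xi_k\|=O(A^{-4i})$. For $k>k'$, Step 1 gives $\|\xi_k'\|\le A^i\|\xi'_{k'}\|=O(A^{-3i})$. Therefore, as $i\to\infty$:
\begin{itemize}
\item the term $k=0$ tends to $1$;
\item the terms with $1\le k\le k_0$ vanish;
\item the remaining terms add up to at most $1/4+o(1)$ in absolute value.
\end{itemize}
So $\varphi'(0)\ge1/2$ for large $i$, however often the orbit of $w$ crosses $O$. It follows that $\varphi(-t_i)<0<\varphi(t_i)$. For some $|t|<t_i$ we thus have $g_t^i(w)\in\ell\cap O$, and $E_{g_t}$ meets $W^s(q_{g_t})$.

The field $X$ is fixed and $t_i\to0$, so these maps converge to $f$ in the $C^r$ topology, also when $r=\infty$. By (G1), $E$ meets $W^s(q)$. This is a contradiction.
\end{proof}

\begin{clly}\label{c-att}
Let $f\in\cR$. Then every branch of every saddle of $Z$ is admissible, and $Z$ is attracting.
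\end{clly}

\begin{proof}
Let $q\in Z$ be a saddle. By Theorem \ref{t-con}, $\Sigma$ meets $W^s(q)$. The intersection is transverse, because either $\Sigma$ is open or $f$ is Kupka--Smale. By the inclination lemma, the unstable curve through each point of the orbit of $q$ is contained in some $Y_j$. Now apply Proposition \ref{p-att}.
\end{proof}

In the next lemma both the past and the future of the orbit may be recurrent. This is where we need $r$ to be finite.

\begin{lemma}\label{l-hom}
Let $r<\infty$, $L\ge5r$ and $f\in\cR$. Then $\cl(W^u(p))\cap\cl(W^s(p))\subset H(p)$ for every saddle $p$.
\end{lemma}

\begin{proof}
Take $\Sigma=W^u(p)$, and let $x\in Z\cap\cl(W^s(p))$. If $x$ is periodic, then $p\dashv x\dashv p$. Corollary \ref{c-att} and Theorem \ref{t-con}, applied to $p$ and to $x$, show that these two points are homoclinically related, so $x\in H(p)$.

Assume now that $x$ is not periodic. Let $O$ be a small ball about $x$ whose closure misses the orbits of $p$ and of the saddles $z_J$. Fix a large integer $n_0$. Since $x$ belongs to the attracting set $Z$, there is an orbit $(a_n)_{n\ge0}$ in $W^s(p)$ that stays within $\delta_0$ of $Z$ and has $a_{n_0}$ as close to $x$ as we like.

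\medskip\noindent\emph{An isolated passage.}
Define $n_0<n_1<\cdots$ as follows. If there is $m>n_j$ with $|a_m-a_{n_j}|\le n_j^{-2}$, let $n_{j+1}$ be such an $m$. All the points $a_{n_j}$ are within $\sum_{n\ge n_0}n^{-2}$ of $a_{n_0}$, so they remain close to $x$. The orbit converges to the orbit of $p$, so the process stops. We obtain $n\ge n_0$ such that $a_n$ is close to $x$ and
\begin{equation}\label{e-iso}
|a_m-a_n|>n^{-2}\qquad\text{for all }m>n .
\end{equation}

By Corollary \ref{c-att}, Lemma \ref{l-track} applies to $a_0,\dots,a_n$. Replace the point $w$ it provides by a backward iterate of bounded order. We obtain a saddle $z$, which is $p$ or one of the $z_J$, a point $w\in W^u(z)$ whose backward orbit avoids $O$, and an integer $i\le n+O(1)$ such that
\[
|f^i(w)-a_n|\le\lambda^{n/2}.
\]
Let $B$ be the ball of radius $\rho=A^{-2n}$ about $a_n$. By (\ref{e-iso}), the future of $a_n$ avoids $B$. The past of $f^i(w)$ avoids $B$ as well. Indeed, if $f^{i-k}(w)\in B$ with $1\le k\le i$, then
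\[
|a_{n+k}-a_n|\le A^k\rho+\lambda^{n/2}<n^{-2},
\]
contrary to (\ref{e-iso}).

\medskip\noindent\emph{The perturbation.}
There is a diffeomorphism $\tau$ supported in $B$ that sends $f^i(w)$ to $a_n$ and whose $C^r$ distance to the identity is
\[
O(\lambda^{n/2}\rho^{-r})=O(A^{-(L/2-2r)n}).
\]
This tends to zero as $n_0\to\infty$. For $g=\tau\circ f$, the point $a_n$ belongs to $W^u(z_g)\cap W^s(p_g)$. A further small perturbation makes this intersection transverse.

By Theorem \ref{t-con}, $W^u(p)$ meets $W^s(z)$ transversally. There are only finitely many possible $z$, so this persists for $g$. By the inclination lemma, $H(p_g)$ meets $O$. Since $g$ is arbitrarily close to $f$, property (G2) shows that $H(p)$ meets $\cl O$. As $O$ is arbitrarily small, $x\in H(p)$.
\end{proof}

\section{Proof of Theorems \ref{thA} and \ref{thB} and of the corollaries}\label{s-pr}

\begin{proof}[Proof of Theorem \ref{thA}]
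Take $L=20$, let $b_0$ be given by Lemma \ref{l-leaf}, and let $f\in\cR$.

Item (1) is clear for sinks. For saddles it is Corollary \ref{c-att} with $\Sigma=W^u(p)$.

If $p\dashv q$, then $q\in\cl(W^u(p))$ by (1). If $q$ is a sink, (2) follows because its basin is open. If $q$ is a saddle, (2) follows from Theorem \ref{t-con} and the Kupka--Smale property.

For (3), let $U\ni x$ be a disc of the basis. Since $x$ is nonwandering, $\Sigma=\bigcup_{n\ge0}f^n(U)$ is of the kind considered in Section \ref{s-att}, and $x\in Z$. By Corollary \ref{c-att}, $Z$ is attracting. So $x\dashv y$ implies $y\in Z\subset\cl\Sigma$.

By (2), two periodic orbits in the same chain recurrence class are homoclinically related, so they have the same homoclinic class. A homoclinic class is contained in a single chain recurrence class, and so is a cycle of homoclinic classes. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
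Take $L=\max(20,5r)$, let $b_1$ be given by Lemma \ref{l-leaf}, and let $f\in\cR$. The statement is clear for sinks, so let $p$ be a saddle. The inclusion $H(p)\subset C(p)\cap\Omega(f)$ always holds.

Let $x\in C(p)\cap\Omega(f)$. Since $p\dashv x$, Corollary \ref{c-att} gives $x\in\cl(W^u(p))$. Let $U\ni x$ be any disc of the basis. The associated set $Z$ is attracting and contains $x$, so it contains $p$. By Theorem \ref{t-con}, $U$ meets $W^s(p)$. Hence $x\in\cl(W^s(p))$. Together with Lemma \ref{l-hom}, this gives
\[
H(p)\subset C(p)\cap\Omega(f)\subset\cl(W^u(p))\cap\cl(W^s(p))\subset H(p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A Lyapunov stable class $H(p)$ contains $W^u(p)$. So it equals $\cl(W^u(p))$, which is attracting. Homoclinic classes are always transitive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A chain transitive subset of $\Omega(f)$ that meets $H(p)$ is contained in $C(p)\cap\Omega(f)=H(p)$. Applied to a transitive set, this gives (1). Applied to a Hausdorff limit of classes $H(p_n)$ with $p_n\to p$, it gives (2). Item (3) holds because periodic points are dense in $H(p)$.
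\end{proof}

\section{Appendix}

We prove Lemma \ref{l-leaf}. By compactness it is enough to treat finite $n$. Choose $\epsilon\le\sigma$ small in terms of $A$ and $\kappa$, and then $b$ much smaller than $\epsilon$. Let $z\in f(R)$ be $n$-regular with vector $v$, and let $e=(0,1)$. Put
\[
W=\{w\in R:\ |Df^k(w)v|>\kappa^k/2\text{ for }1\le k\le n\}.
\]

\medskip\noindent\emph{A contracted direction field on $W$.}
Define $s_k=s_k(w)$ by requiring $Df^k(w)(e+s_kv)$ to be orthogonal to $Df^k(w)v$. Since $|\det Df|\le Ab$,
\[
|Df^k(w)(e+s_kv)|\le2(Ab/\kappa)^k .
\]
We have $|s_1|\le2b/\kappa$. By orthogonality,
\[
|s_{k+1}-s_k|\le\frac{|Df^{k+1}(w)(e+s_kv)|}{|Df^{k+1}(w)v|}\le\frac{4A}{\kappa}\Big(\frac{Ab}{\kappa^2}\Big)^k .
\]
So, for small $b$, the $C^1$ vector field $T=e+s_nv$ satisfies $|T-e|\le\epsilon$ and
\[
|Df^k(w)T|\le2\Big(\frac{Ab}\kappa\Big)^k+\frac{8A}\kappa\Big(\frac{A^2b}{\kappa^2}\Big)^k\le\frac{\epsilon^k}2\qquad(1\le k\le n).
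\]
As long as it stays in $W$, the integral curve of $T$ through $z$ is therefore a graph over the $y$-axis of slope at most $2\epsilon$, and $f^k$ contracts it by $\epsilon^k$. It remains to show that this curve does not approach the boundary of $W$ in $R$.

\medskip\noindent\emph{The curve stays in $W$.}
Let $w$ be a point of the curve, and put $\Delta_k=Df(f^k(w))-Df(f^k(z))$. Then
\[
\|\Delta_k\|\le5A\epsilon^{\max(k,1)} .
\]
For $k=0$ this uses $\|D\partial_yf\|<b$. Put $u_k=Df^k(z)v$ and $u'_k=Df^k(w)v$. We have
\[
|u_{k+1}\wedge u'_{k+1}|\le Ab\,|u_k\wedge u'_k|+A^{2k+1}\|\Delta_k\| .
\]
By induction, $|u_k\wedge u'_k|\le10A^{2k}\epsilon^{k/2}$. So the sine of the angle between $u_k$ and $u'_k$ is zero for $k=0$, and for $k\ge1$ it is at most
\[
20(A/\kappa)^{2k}\epsilon^{k/2}\le\epsilon^{k/4}.
\]
Hence the growth factors $\gamma_k=|u_{k+1}|/|u_k|$ and $\gamma'_k=|u'_{k+1}|/|u'_k|$ differ by at most $7A\epsilon^{\max(k,1)/4}$. On the other hand, $\gamma_k\ge\kappa^{k+1}/A^k$. For small $\epsilon$ it follows that
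\[
\sum_{k<n}|\gamma'_k/\gamma_k-1|<1/4,
\]
and so $|u'_k|\ge\frac34|u_k|\ge\frac34\kappa^k$ for all $k\le n$.

Thus the curve stays in a compact subset of $W$. Its horizontal variation is at most $4\epsilon<1/A$, so it does not reach the vertical sides of $R$. It therefore extends to $y=\pm1$, and it is a leaf of order $n$. \qed

\end{document}
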